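\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[An abelian Livshits theorem for sets of full growth]{An abelian Livshits theorem for sets of periodic orbits of full growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth function which integrates to zero over a set of periodic orbits of full exponential growth rate of a transitive Anosov flow is given by a closed 1-form. Nothing is assumed about the homology classes of these orbits, the dimension or the rate of mixing. We deduce this from a non-concentration estimate for periods which also applies to pairs of orbit equivalent flows. As an application, every set of free homotopy classes of full growth rate determines the marked length spectrum of a negatively curved manifold. Examples show that the growth rate cannot be lowered and that smoothness cannot be replaced by H\"older continuity.
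\end{abstract}
\maketitle

\section{Introduction}

Let $X^t\colon M\to M$ be a transitive Anosov flow generated by a vector field $X$. By the theorem of Livshits~\cite{Liv}, a H\"older function $\phi$ has the form $L_Xu$ exactly when its \emph{periods}, that is, its integrals over periodic orbits, all vanish. Gogolev and Rodriguez Hertz~\cite{GRH} studied the more general equation
$$
\phi=\omega(X)+L_Xu,
$$
where $\omega$ is a closed 1-form, and called such functions \emph{abelian coboundaries}. Their abelian Livshits theorem~\cite[Theorem 3.5]{GRH} concerns homologically full flows, which have a periodic orbit in every integral homology class. It says that $\phi$ is an abelian coboundary once its periods vanish on all homologically trivial orbits.

Several authors have since reduced the amount of periodic data. Sharp~\cite{Sh2} showed that a positive proportion of the homologically trivial orbits is enough, and treated amenable covers. Pollicott and Sharp~\cite{PS} allowed the orbits which close up in any regular cover on which the flow is transitive. For the classical equation, a positive proportion theorem is due to Dilsavor and Marshall Reber~\cite{DM}.

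The parallel problem in geometry is to decide which sets of free homotopy classes determine the marked length spectrum of a negatively curved metric. Cantrell and Reyes~\cite{CR} proved that it is enough to have full growth rate with respect to all metrics simultaneously. When size is measured with one metric, the best result we know is that of Cantrell~\cite{C2}: it suffices that the density of the set among the classes of length at most $T$ decays more slowly than $T^{-1/2}$. He suggested that any polynomial decay should suffice, and asked for a corresponding Livshits theorem.

In this paper we find the exact exponential threshold in both problems. We prove that, for any $C^\infty$ transitive Anosov flow, a $C^\infty$ function whose periods vanish on a set of orbits of growth rate $h_{top}$ is an abelian coboundary. The set is otherwise arbitrary, and its density may decay at any subexponential rate. Orbits can also be counted with H\"older weights, and then the homologically trivial orbits of a homologically full flow become a special case. Likewise, full growth rate with respect to a single metric is enough to determine the marked length spectrum, in every dimension. Both statements fail at every smaller growth rate. Unlike the earlier Livshits theorems, ours requires more than H\"older continuity, and we show that this is unavoidable.

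The proof studies the periodic cycle functionals of Katok and Kononenko~\cite{KK}, in the version of~\cite{GRH}, on small quadrilaterals. For $\phi=1$ this gives the temporal distance function used by Chernov~\cite{Ch} and Dolgopyat~\cite{D}. We show that this function is either identically zero or rarely small. Our approximation by jets of invariant manifolds is related to the templates of Tsujii and Zhang~\cite{TZ} in dimension three. Building on their work, Leclerc~\cite{Le} obtained a non-concentration estimate of the same type as Proposition~\ref{prop_nc} in the setting of area preserving surface diffeomorphisms. To handle all dimensions, and two smooth structures at once, we use Yomdin's theory and an inequality of Lasota--Yorke type for the graph transform.

\subsection*{Organization}
Section~2 contains the statements of the main results. In Section~3 we prove that the temporal distance function vanishes either identically or to bounded order. In Section~4 we estimate the measure of the set where it is small, and in Section~5 we pass to periodic orbits. Section~6 gives the applications to conjugacy and to the marked length spectrum. Section~7 contains two examples and a question.

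\subsection*{Notation}
Manifolds carrying Anosov flows are closed and connected, flows are smooth, and smooth means $C^\infty$. Periodic orbits are prime and $\ell(\gamma)$ denotes the length of $\gamma$. We write $W^s,W^u$ for the strong and $W^{cs},W^{cu}$ for the weak invariant foliations, and $W^s_r(x)$, $W^u_r(x)$ for closed balls of radius $r$ in the leaves. The positive constants $C$ and $c$ may change from line to line.

\section{Sets of full pressure}

Given a set $E$ of periodic orbits and a H\"older function $\psi\colon M\to\R$, let
$$
Z_\psi(E,T)=\sum_{\gamma\in E,\ T<\ell(\gamma)\le T+1}\exp\int_\gamma\psi .
$$
If $E$ consists of all periodic orbits, then $\limsup\frac1T\log Z_\psi(E,T)$ is the pressure $P(\psi)$.

\begin{definition}
The set $E$ has \emph{full pressure} if $\limsup_{T\to\infty}\frac1T\log Z_\psi(E,T)=P(\psi)$ for some H\"older function $\psi$.
\end{definition}

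Every set of exponential growth rate $h_{top}$ has full pressure, with $\psi=0$. For a homologically full flow, Sharp~\cite{Sh1} proved that the homologically trivial orbits have growth rate $P(\xi(X))$ for a certain closed 1-form $\xi$. The potential $\psi=\xi(X)$ gives weight one to these orbits. Hence they form a set of full pressure, and so does every subset with the same growth rate.

\begin{theorem}\label{thm_livshits}
Let $X^t\colon M\to M$ be a transitive Anosov flow and let $\phi\in C^\infty(M)$. Assume that $\int_\gamma\phi=0$ for all $\gamma$ in a set of full pressure. Then $\phi=\omega(X)$ for a smooth closed 1-form $\omega$. The same is true if we only assume that $|\int_\gamma\phi|\le e^{-\eps\ell(\gamma)}$ on this set, for some $\eps>0$.
\end{theorem}

We will prove a quantitative statement which involves two flows. Let $X_i^t\colon M_i\to M_i$, $i=1,2$, be transitive Anosov flows and let $H\colon M_1\to M_2$ be an orbit equivalence preserving the direction of time. After adjusting $H$ along the orbits we may assume that it is H\"older~\cite[Theorem 19.1.5]{KH}. Given $\phi_i\in C^\infty(M_i)$ and a periodic orbit $\gamma$ of $X_1^t$, put
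$$
\Pi(\gamma)=\int_\gamma\phi_1-\int_{H\gamma}\phi_2 .
$$

\begin{theorem}\label{thm_main}
One of the following holds.
\begin{itemize}
\item[(i)] There is a smooth closed 1-form $\omega$ on $M_1$ such that $\Pi(\gamma)=\int_\gamma\omega$ for all periodic orbits $\gamma$.
\item[(ii)] For every H\"older function $\psi\colon M_1\to\R$ there are $C,\delta>0$ such that
$$
Z_\psi(\Pi^{-1}(I),T)\le C\,|I|^\delta\,\frac{e^{P(\psi)T}}{T}
$$
for all $T\ge1$ and all intervals $I\subset\R$ with $e^{-T}\le|I|\le1$.
\end{itemize}
In particular, (i) holds if, for some $\eps>0$, we have $|\Pi(\gamma)|\le e^{-\eps\ell(\gamma)}$ on a set of full pressure.
\end{theorem}

For the last assertion, assume $\eps\le1$ and take $I=[-e^{-\eps T},e^{-\eps T}]$ in (ii). The alternative itself is proved in Sections~3--5.

\begin{proof}[Proof of Theorem~\ref{thm_livshits}]
Apply Theorem~\ref{thm_main} with $X_1=X_2=X$, $\phi_1=\phi$ and $\phi_2=0$. All periods of $\phi-\omega(X)$ vanish, so this function equals $L_Xu$ with $u$ smooth~\cite{Liv,LMM}. Now replace $\omega$ by $\omega+du$.
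\end{proof}

\begin{remark}
Consider the number of distinct values of $\Pi$ on the orbits of length at most $T$. In case (i) it grows at most polynomially. In case (ii), taking $\psi=0$, we see that it grows exponentially. For $\phi_1=1$ and $\phi_2=0$ this is a dichotomy for the number of distinct lengths of periodic orbits.
\end{remark}

\section{Periodic cycle functionals of small loops}

In Sections~3--5 we write $X=X_1$ and $M=M_1$. We use an adapted metric on $M$, so that $X^t$ contracts $W^s$ and $X^{-t}$ contracts $W^u$ by $e^{-\lambda t}$ for all $t\ge0$. We rescale it so that balls of radius $10$, and their images under $H$, lie well inside local product charts. Let
$$
W^s(x;t)=X^tW^s_1(X^{-t}x),\qquad W^u(x;t)=X^{-t}W^u_1(X^tx).
$$
By transitivity and local product structure there is $T_0$ such that for all $x,x'\in M$ and $T\ge0$
\begin{equation}\label{eq_trans}
X^{T'}W^u_1(x)\cap W^s(x';T)\ne\varnothing\quad\text{for some }T'\in[T,T+T_0].
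\end{equation}

\subsection{The temporal distance function}
Define a continuous 1-form $\theta_i$ on $M_i$ by $\theta_i(X_i)=\phi_i$ and
$$
\theta_i|_{E^s}=-\int_0^\infty d(\phi_i\circ X_i^t)\,dt,\qquad
\theta_i|_{E^u}=\int_{-\infty}^0d(\phi_i\circ X_i^t)\,dt .
$$
Then
\begin{equation}\label{eq_theta}
(X_i^t)^*\theta_i=\theta_i+d\int_0^t\phi_i\circ X_i^s\,ds .
\end{equation}
The integrals defining $\theta_i$ converge with all derivatives along the respective strong leaves. Together with~\eqref{eq_theta} this shows that $\theta_i$ is smooth and closed on each weak leaf. The local leaves, and the restrictions of $\theta_i$ to them, vary continuously in the $C^\infty$ topology.

Call a path in $M$ \emph{adapted} if it consists of finitely many continuous legs, each lying in a weak stable or a weak unstable leaf. Since $H$ preserves the weak foliations, we can define
$$
PCF_\gamma=\int_\gamma\theta_1-\int_{H\gamma}\theta_2
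$$
for adapted paths. On periodic orbits $PCF_\gamma=\Pi(\gamma)$. For nearby points $y$ and $z$ let $\Delta(y,z)$ be the value of $PCF$ on the small loop which starts at $y$ and runs through $W^{cs}_{loc}(y)$, $W^{cu}_{loc}(z)$, $W^{cs}_{loc}(z)$ and $W^{cu}_{loc}(y)$, in this order. This number does not change when the loop slides along the orbits and stays small. It is additive when the quadrilateral is cut in two by a weak stable or a weak unstable plaque.

The next lemma is a version of~\cite[Theorem 3.3]{GRH}.

\begin{lemma}\label{lemma_zero}
If $\Delta$ vanishes on a neighborhood of the diagonal, then case (i) of Theorem~\ref{thm_main} holds.
\end{lemma}

\begin{proof}
In a small product neighborhood of a point $o$ let $u(y)=PCF_\gamma$, where $\gamma$ goes from $o$ to $y$ along a weak stable and then a weak unstable plaque. The increments of $u$ along weak unstable plaques are given by $PCF$. Since $\Delta=0$, the opposite order of legs defines the same function, so the same is true along weak stable plaques. Nearby points are joined by short adapted paths, hence any two such local functions differ by a locally constant function. These differences form a \v Cech cocycle, whose class in $H^1(M,\R)$ takes the value $PCF_\gamma$ on every adapted loop $\gamma$. Let $\omega$ represent this class.
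\end{proof}

\emph{From now until the end of Section~5 we assume that $\Delta$ does not vanish identically on any neighborhood of the diagonal.} The goal of this section is the following.

\begin{theorem}\label{thm_order}
There is $K$ such that every ball in $M$ of sufficiently small radius $r$ contains points $y,z$ with $|\Delta(y,z)|\ge r^K$.
\end{theorem}

It is easy to find such points somewhere in $M$. Namely, let
$$
D(t)=\max\{|\Delta(y,z)|:\ x\in M,\ y\in W^s(x;t),\ z\in W^u_1(x)\}.
$$

\begin{lemma}\label{lemma_D}
There are $C_0>0$ and $\kappa\in(0,1)$ such that $e^{-C_0t}\le D(t)\le e^{-2\kappa t}$ for large $t$. Let $B=1+C_0/\kappa$. If $m$ is large and $n>0$, then $D(t+n)\le e^{-\kappa n}D(t)$ for some $t\in[m,Bm]$.
\end{lemma}

\begin{proof}
After applying $X^{-t/2}$, a loop from the definition of $D(t)$ becomes exponentially small, and so does its image under $H$. The forms $\theta_i$ are bounded, which gives the upper bound. For the lower bound fix $y\in W^s(x)$ and $z\in W^u(x)$, very close to $x$, with $\Delta(y,z)\ne0$. Join $x$ to $y$ by a chain of at most $e^{Ct}$ points $x_j$ with $x_{j+1}\in W^s(x_j;t)$. Additivity gives $|\Delta(y,z)|\le e^{Ct}D(t)$.

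If the last statement fails, let $j$ be the first integer with $m+jn>Bm$. Then $e^{-2\kappa jn}\ge D(m+jn)>e^{-\kappa jn-C_0m}$, so $jn<(B-1)m$, a contradiction.
\end{proof}

\subsection{Jets of stable leaves}
For $z\in W^u_4(x)$ let $H_xz$ be the point of $W^u_{loc}(Hx)$ on the local orbit of $Hz$.

\begin{lemma}\label{lemma_jets}
Let $N\ge1$. There are continuous maps $\tau_i\colon M_i\to\R^{d_i}$ with Lipschitz inverses and compactly supported smooth flows $Y_i^t$ on $\R^{d_i}$ such that $Y_i^t\circ\tau_i=\tau_i\circ X_i^t$ and the following holds. Put $d=d_1+d_2$ and $\tau_x(z)=(\tau_1z,\tau_2H_xz)\in\R^d$. If $y\in W^s_1(x)$ is close enough to $x$, then there is $\hat g\in C^\infty(\R^d)$ with
$$
|\Delta(y,z)-\hat g(\tau_xz)|\le C\operatorname{dist}(x,y)^N,\qquad z\in W^u_4(x),
$$
and $\|\hat g\|_{C^R}\le C_R$ for all $R$. The constants do not depend on $x$ and $y$.
\end{lemma}

\begin{proof}
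Let $J_i$ be the manifold of $N'$-jets, at points of $M_i\times\{0\}$, of submanifolds of $M_i\times\R$ of dimension $\dim W^{cs}$. The flow $(z,a)\mapsto(X_i^tz,a+\int_0^t\phi_i(X_i^sz)ds)$ commutes with vertical translations, so it induces a smooth flow on $J_i$. Let $L_z$ be the graph of the primitive of $\theta_i$ on $W^{cs}_{loc}(z)$ which vanishes at $z$, and let $\tau_i(z)$ be its jet at $(z,0)$. By~\eqref{eq_theta} the map $\tau_i$ is equivariant. Embed $J_i$ properly in some $\R^{d_i}$, extend the generating vector field, and cut it off away from the compact set $\tau_i(M_i)$. This defines $Y_i^t$.

Let $z^*=W^{cs}_{loc}(z)\cap W^u_{loc}(y)$. The contribution of $\theta_1$ to $\Delta(y,z)$ is
$$
\int_y^x\theta_1+\int_x^z\theta_1+\int_z^{z^*}\theta_1+\int_{z^*}^y\theta_1 .
$$
The first term is constant. The second and the fourth are uniformly smooth functions of $z\in W^u_{loc}(x)$ and $z^*\in W^u_{loc}(y)$, which we extend smoothly to $M$. The pair $(z^*,\int_z^{z^*}\theta_1)$ is the point where $L_z$ meets $W^u_{loc}(y)\times\R$, and this intersection is uniformly transverse.

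Write $L_z$ as a graph in a chart around $x$, and replace it by the graph of its Taylor polynomial of degree $N'$ at $z$. The intersection point moves by at most $C\operatorname{dist}(z,z^*)^{N'}$. By the implicit function theorem the new intersection point is a uniformly smooth function of the jet, defined on a neighborhood of fixed size of $\tau_1(W^u_4(x))$. After a cutoff we obtain a smooth function on $\R^{d_1}$.

The same argument, with $Hx$, $Hy$ and $H_xz$, applies to $\theta_2$. Since $H$ and the holonomies are H\"older, both errors are at most $C\operatorname{dist}(x,y)^{\alpha N'}$, where $\alpha>0$ does not depend on $N'$. Take $N'\ge N/\alpha$.
\end{proof}

We put $Q(x)=\tau_x(W^u_4(x))\subset\R^d$.

\subsection{Coverings by smooth cells}
A \emph{$k$-cell of class $R$} is the image of a $C^R$ map from $[0,1]^k$ to a Euclidean space whose derivatives of orders $1,\dots,R$ have norm at most one. A $0$-cell is a point. For $S\subset\R^d$ let $\cN_{k,R}(S,\rho)$ be the least number of such cells whose closed $\rho$-neighborhoods cover $S$. We recall three results of Yomdin and Gromov. Here $k\le d$, cells are of class $R$, and $C_R$ depends only on $R$ and $d$.
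\begin{itemize}
\item[(Y1)] If $P\ne0$ is a polynomial of degree at most $R$, then $\{P=0\}\cap[0,1]^k$ is a union of at most $C_R$ cells of dimension $k-1$ (\cite{Gr}, see also~\cite{Bu}).
\item[(Y2)] If $\chi\colon[0,1]^k\to\R^d$ satisfies $\|D^R\chi\|\le\Lambda$, $\Lambda\ge1$, then the part of its image in any unit ball is covered by $C_R\Lambda^{k/R}$ cells of dimension $k$ (\cite{Y2,Gr}).
\item[(Y3)] If $P$ is a polynomial of degree at most $R$ and $\rho>0$, then the values of $P$ on $\{|\nabla P|\le\rho\}\cap[0,1]^k$ are covered by $C_R$ intervals of length $\rho$ (\cite{Y1}).
\end{itemize}

The first of the next two lemmas is Yomdin's iteration argument~\cite{Y2} in our setting.

\begin{lemma}\label{lemma_push}
There is $C_1$ such that the following holds for every $R$ and all $t\ge t(R)$. Let $x'\in X^tW^u_3(x)$, let $S=\tau_x(X^{-t}W^u_4(x'))\subset Q(x)$ and let $0<\rho\le e^{-2C_1t}$. Then
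$$
\cN_{k,R}(Q(x'),e^{C_1t}\rho)\le e^{C_1t/R}\,\cN_{k,R}(S,\rho).
$$
\end{lemma}

\begin{proof}
For $z\in X^{-t}W^u_4(x')$ we have $H_{x'}X^tz=X_2^sH_xz$, with $s$ continuous in $z$ and comparable to $t$. Both $H_x$ and $H_{x'}$ take values in strong unstable leaves, so $s$ is constant. Hence $Y_1^t\times Y_2^s$ maps $S$ onto $Q(x')$.

Fix a large $L=L(R)$ and let $l=\lfloor t/L\rfloor$ and $f=Y_1^{t/l}\times Y_2^{s/l}$. Then $\|Df\|\le e^{CL}$, with $C$ independent of $R$ and $L$. Magnify $\R^d$ by a factor depending on $R$ and $L$ so that all derivatives of $f$ of orders $1,\dots,R$ are at most $e^{CL}$. Let $S'$ be the magnified closed $\rho$-neighborhood of $S$. Strong unstable plaques shrink in backward time and the $\tau_i$ are uniformly continuous. Therefore, if $C_1$ and $t$ are large, $f^jS'$ lies in a unit ball for all $0\le j\le l-l_0$, where $l_0$ depends only on $R$ and $L$.

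If $\chi$ parametrizes a cell, then $\|D^R(f\circ\chi)\|\le C_Re^{CL}$. By (Y2), a covering of a subset of $f^{j-1}S'$ by cells yields a covering of its image by at most $C_Re^{CLd/R}$ times as many cells, as long as $j\le l-l_0$. The magnification and the last $l_0$ steps cost a factor $C_{R,L}$. Thus the image under $f^l$ of the part of an original cell lying in $S'$ is covered by $C_{R,L}(C_Re^{CLd/R})^l$ cells. For $L\ge R\log C_R$ and large $t$ this is at most $e^{C_1t/R}$. Finally, $f^l$ is $e^{C_1t}$-Lipschitz.
\end{proof}

\begin{lemma}\label{lemma_sard}
Let $\hat g$ be as in Lemma~\ref{lemma_jets}, let $S$ be a $k$-cell of class $R$, $1\le k\le d$, and let $0<\rho<1$. There is a union $V$ of at most $C_R\rho^{-2d/R}$ intervals of length $\rho$ such that for all $a\notin V$
$$
\cN_{k-1,R}\big(S\cap\{|\hat g-a|\le\rho^2\},2\rho\big)\le C_R\rho^{-2d/R}.
$$
\end{lemma}

\begin{proof}
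Let $\chi$ parametrize $S$. Divide $[0,1]^k$ into at most $C_R\rho^{-2d/R}$ cubes, on each of which $\hat g\circ\chi$ is $\rho^2$-close to a Taylor polynomial $P$ of degree less than $R$. Consider one cube and rescale it to $[0,1]^k$. Include in $V$ the $2\rho^2$-neighborhoods of the intervals given by (Y3).

If $a\notin V$, then $|\nabla P|>\rho$ wherever $|P-a|\le2\rho^2$. From any such point, a gradient line of length at most $2\rho$ leads to $\{P=a\}$ or to the boundary of the cube. By (Y1) these two sets are unions of $C_R$ cells of dimension $k-1$. After subdivision the same holds for their images under $\chi$, which is $1$-Lipschitz.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_order}}
The idea is as follows. If $\Delta$ is extremely small on one ball, then the function $\Delta(y,\cdot)$ is almost constant on many small pieces of an unstable plaque. The plaque is connected, so one of these constants is a regular value of $\hat g$. The corresponding piece of $Q(x)$ lies in a set of smaller dimension, and the flow expands it to a whole set $Q(x')$. This cannot go on forever.

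Let $A=C_0B+2$ and apply Lemma~\ref{lemma_jets} with $N\ge3A/\lambda$. This fixes $d$ and $C_1$. For $0\le k\le d$ consider the following statement.
\begin{itemize}
\item[$(P_k)$] For all $\eps,K>0$ and $R\ge1$ there are arbitrarily large real numbers $m$ such that
\begin{itemize}
\item[(a)] $|\Delta|\le e^{-Km}$ for all pairs of points in some ball of radius $e^{-\eps m}$;
\item[(b)] $\cN_{k,R}(Q(x),e^{-Km})\le e^{\eps m}$ for some $x\in M$.
\end{itemize}
\end{itemize}
If the theorem is false, then $(P_d)$ holds, because bounded sets are covered by boundedly many unit cubes. On the other hand $(P_0)$ is false, because $Q(x)$ has a Lipschitz map onto $W^u_4(x)$ and so $\cN_{0,R}(Q(x),\rho)\ge c/\rho$. It remains to prove that $(P_k)$ implies $(P_{k-1})$.

Since $m$ can be rescaled, it is enough to check $(P_{k-1})$ for $K=1$, for a given $R$ and for a given $\eps<\min(1,1/(4C_1))$. Let $B'=B+A/\kappa$. We apply $(P_k)$ with a number $\eps'$ much smaller than $\eps$, with $R'\ge\max(R,1/\eps')$ and with $K'=3A+2C_1(B'+1)$. We get a large $m$, a ball as in (a) with center $o$, and a point $x_0$ as in (b). Put
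$$
n=\eps m,\qquad\rho=e^{-Am}.
$$
Below, the constants $C$ in the exponents do not depend on $\eps'$, $R'$ and $m$.

\emph{Step 1: the choice of a plaque.} Take $t\in[m,Bm]$ from Lemma~\ref{lemma_D}. Note that $\rho\le e^{-\kappa n}D(t)$. Choose $x_*$, $y\in W^s(x_*;t)$ and $z_*\in W^u_1(x_*)$ with $|\Delta(y,z_*)|=D(t)$. By~\eqref{eq_trans} there is a point
$$
x\in X^{T'}W^u_1(x_0)\cap W^s(x_*;B'm),\qquad B'm\le T'\le(B'+1)m .
$$
Lemma~\ref{lemma_push} gives
\begin{equation}\label{eq_cover}
\cN_{k,R'}(Q(x),\rho^3)\le e^{C\eps'm}.
\end{equation}
Let $g(z)=\Delta(y,z)$ for $z\in W^u_4(x)$. Since $\operatorname{dist}(x,y)\le2e^{-\lambda m}$, Lemma~\ref{lemma_jets} provides $\hat g$ with $|g-\hat g\circ\tau_x|\le C\rho^3$.

We have $g(x)=0$. At the point $W^u_2(x)\cap W^{cs}_{loc}(z_*)$ the value of $g$ is $\Delta(y,z_*)-\Delta(x,z_*)$, and $|\Delta(x,z_*)|\le D(B'm)\le\rho^2$. As $W^u_2(x)$ is connected, its image under $g$ contains an interval of length $D(t)/2$.

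For $z\in W^u_3(x)$ let $y_z=W^s_{loc}(z)\cap W^{cu}_{loc}(y)$. Additivity gives
\begin{equation}\label{eq_add}
g(z')-g(z)=\Delta(y_z,z').
\end{equation}
We have $X^{-t}y\in W^s_2(X^{-t}x)$, and $X^{-t}z$ is very close to $X^{-t}x$. Hence $X^{-t}y_z\in W^s_3(X^{-t}z)$, and so $y_z\in W^s(z;t-t_0)$ with $t_0=\lambda^{-1}\log3$. Applying $X^{n+t_0}$ to the loop in~\eqref{eq_add}, we obtain
\begin{equation}\label{eq_osc}
|g(z')-g(z)|\le D(t+n)\le e^{-\kappa n}D(t),\qquad z'\in W^u(z;n+t_0).
\end{equation}

\emph{Step 2: regular values.} Apply Lemma~\ref{lemma_sard} to each cell of the covering~\eqref{eq_cover}, and let $V$ be the union of all the resulting intervals. There are at most $e^{C\eps'm}$ of them. If $\eps'$ is small enough, the $e^{-\kappa n}D(t)$-neighborhood of $V$ has measure at most
$$
3e^{C\eps'm-\kappa\eps m}D(t)<D(t)/2 .
$$
So $g(z)$ lies outside this neighborhood for some $z\in W^u_2(x)$. By~\eqref{eq_osc}, $g$ takes no value from $V$ on $W^u(z;n+t_0)$.

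\emph{Step 3: a piece on which $g$ is almost constant.} Let $T_1=2\eps'm/\lambda$. By~\eqref{eq_trans} there are $z_1\in W^u(z;n+t_0)$ and $t_1\in[n,n+t_0+T_1+T_0]$ such that $X^{t_1}z_1\in W^s(o;T_1)$. Put
$$
a=g(z_1)\notin V,\qquad x'=X^{t_1+T_1}z_1,\qquad U=X^{-t_1-T_1}W^u_4(x').
$$
For $z_2\in U$ the points $X^{t_1}z_2$ and $X^{t_1}y_{z_1}$ lie within $5e^{-2\eps'm}$ of $o$, hence in the ball from (a). By~\eqref{eq_add}, $|g(z_2)-a|\le e^{-K'm}\le\rho^3$. Therefore each point of $\tau_x(U)$ is $\rho^3$-close to a point of one of our cells at which $|\hat g-a|\le C\rho^3\le\rho^2$. Lemma~\ref{lemma_sard} now gives
$$
\cN_{k-1,R'}(\tau_x(U),3\rho)\le e^{C\eps'm}.
$$
Finally, $\eps m\le t_1+T_1\le2\eps m$ and $\rho\le e^{-2m}$. So Lemma~\ref{lemma_push} applies and yields
$$
\cN_{k-1,R}(Q(x'),e^{-m})\le e^{C\eps'm}\le e^{\eps m}.
$$
This is (b) for $k-1$, and (a) is inherited. \qed

\section{Non-concentration}

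We code $X^t$ by a Markov family of small rectangles $\cR_j$, see~\cite{Bow,PP}. This gives a transitive subshift of finite type $\sigma\colon\Sigma\to\Sigma$ and H\"older maps $\pi\colon\Sigma\to\bigcup\cR_j$ and $r\colon\Sigma\to(0,\infty)$ with $\pi\sigma x=X^{r(x)}\pi x$. Words are always admissible. The word $w=w_0\dots w_n$ has length $n$, its cylinder is denoted by $[w]$, and words are concatenated by identifying their end symbols.

Let $\Sigma_i^-$ be the set of pasts $p=(\dots p_{-1}p_0)$ with $p_0=i$, let $\Sigma_j^+$ be the set of futures $q=(q_0q_1\dots)$ with $q_0=j$, and let $\Omega_{ij}=\Sigma_i^-\times\Sigma_j^+$. Then $\Sigma=\bigcup\Omega_{ii}$. A past determines a weak unstable plaque and a future determines a weak stable plaque. If $x_0=x_0'$, we write $\Delta(x,x')$ for $\Delta(\pi x,\pi x')$.

\begin{proposition}\label{prop_nc}
Let $\mu$ be the Gibbs measure of a H\"older potential on $\Sigma$. There are $C,\delta>0$ such that for all $x'\in\Sigma$ and $\rho>0$
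$$
\mu\{x:\ x_0=x_0',\ |\Delta(x,x')|\le\rho\}\le C\rho^\delta .
$$
\end{proposition}

Let $g$ be a function on $\Omega_{ij}$, let $a$ be a word ending with $i$ and let $b$ be a word starting with $j$. We write $g_{a,b}(p,q)=g(pa,bq)$ for the restriction of $g$ to the corresponding cylinder. It is again a function on one of the spaces $\Omega_{i'j'}$.

\begin{lemma}\label{lemma_LY}
For every $A>0$ there are $n\ge1$, $\eps>0$ and positively homogeneous functionals $\|\cdot\|_*\colon C(\Omega_{ij})\to[0,\infty]$ such that, for all $g$ and all words $a,b$ of length $n$ as above,
\begin{enumerate}
\item $\|g\|_\infty\le\|g\|_*$, and the set $\{\|g\|_*\le1\}$ is equicontinuous;
\item $\sup_{x'}\|\Delta(\cdot,x')\|_*<\infty$;
\item $\|g_{a,b}\|_*\le e^n\|g\|_*$;
\item if $\|g\|_\infty\le\eps\|g\|_*$, then $\|g_{a,b}\|_*\le e^{-An}\|g\|_*$.
\end{enumerate}
\end{lemma}

We first deduce the proposition, by a porosity argument.

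\begin{proof}[Proof of Proposition~\ref{prop_nc}]
The set $\pi[x_{-k}\dots x_k]$ contains a ball of radius $ce^{-Ck}$ in the transversal. Indeed, every rectangle contains the product of a stable and an unstable disc of fixed size. By the Markov property we can pull back the unstable disc from time $k$ and push forward the stable disc from time $-k$, and the product of the resulting discs lies in $\pi[x_{-k}\dots x_k]$.

Let $g=\Delta(\cdot,x')$. By additivity, the value of $\Delta$ at two points of a cylinder is an alternating sum of four values of $g$ on that cylinder. Hence Theorem~\ref{thm_order} gives constants $c_0,K>0$ such that
\begin{equation}\label{eq_lower}
\sup_{[x_{-k}\dots x_k]}|g|\ge c_0e^{-Kk}\qquad\text{whenever }x_0=x_0'.
\end{equation}

Apply Lemma~\ref{lemma_LY} with $A=4(K+1)$. Given $x$, let $g_l$ be the restriction of $g$ to $[x_{-ln}\dots x_{ln}]$, which we call the cylinder of generation $l$. Call $l$ \emph{good} if $\|g_l\|_\infty>\eps\|g_l\|_*$. If $L'$ of the indices $0\le l<L$ are not good, then
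$$
c_0e^{-KLn}\le\|g_L\|_*\le Ce^{Ln-AL'n}.
$$
So, for large $L$ and every $x$, at least half of these indices are good.

By equicontinuity there is a fixed $k\ge1$ such that, whenever $l$ is good, the cylinder of generation $l$ contains a cylinder of generation $l+k$ on which $|g|\ge\|g_l\|_\infty/2$. Choose one and call it the \emph{hole}. By the Gibbs property its relative measure is at least some $c_1>0$.

Let $l_1$ be the first good index, and let $l_{j+1}$ be the first good index which is at least $l_j+k$. Whether $l_j=l$ depends only on the cylinder of generation $l$, and that cylinder also decides whether $x$ lies in the earlier holes. Hence the set of $x$ which miss the holes at $l_1,\dots,l_J$ has measure at most $(1-c_1)^J$. For $J=\lfloor L/2k\rfloor$ we have $l_J<L$, so by~\eqref{eq_lower} this set contains $\{|g|<\frac{c_0}2e^{-KLn}\}$. As $L$ is an arbitrary large integer, the proposition follows.
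\end{proof}

To prove the lemma we regard $\Delta$ as a smooth function of the invariant manifolds themselves. The space of these manifolds is infinite dimensional, but restriction to a cylinder becomes composition with one of finitely many fixed maps.

\subsection{The graph transform}
We describe the construction for the unstable direction of one of the flows. Pick $o_j\in\cR_j$, or $o_j\in H\cR_j$ for the second flow. On the local section $\exp_{o_j}(E^u\oplus E^s)$ use coordinates $(u,s)\in\R^{d_u}\times\R^{d_s}$ given by isometries of $E^u$ and $E^s$ followed by a large magnification. We slide the rectangle into this section along the orbits.

Call a word \emph{elementary} if some orbit segment of $X^t$ with this itinerary has duration between $T_*$ and $3T_*$. There are finitely many such words, and for some $n_0$ every word of length $n_0$ is a concatenation of them. For an elementary word $w$ let $f_w$ be the Poincar\'e map between the sections along this itinerary, and let $F_w$ be the integral of $\phi_i$ over the connecting orbit segments.

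We choose $T_*$ large, then the magnification large, and then the rectangles small. Then $f_w$ and $f_w^{-1}$ are defined on the product of the unit balls. There they are as $C^1$-close as we wish to a block diagonal linear map, which expands $u$ and contracts $s$ by a factor at least $10$, and to its inverse. Moreover, the weak unstable plaque of a past $p$ meets the section in the graph of a map $h_p$, defined on the closed unit ball $\mathbb B\subset\R^{d_u}$, with $\|h_p\|_{C^1}\le1/4$. Let $\eta_p\colon\mathbb B\to\R$ be the primitive of $\theta_i$ along this graph with $\eta_p(0)=0$.

Consider the Fr\'echet space of smooth pairs $(h,\eta)\colon\mathbb B\to\R^{d_s}\times\R$ with $\eta(0)=0$. For $\|h\|_{C^1}<1/2$ define $\Gamma_w(h,\eta)=(\tilde h,\tilde\eta)$ by
$$
f_w(\beta(u),h(\beta(u)))=(u,\tilde h(u)),\qquad
\tilde\eta=\big(\eta+F_w(\cdot,h(\cdot))\big)\circ\beta-\mathrm{const}.
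$$
The first equation determines $\beta\colon\mathbb B\to\mathbb B$, and we have $\|D\beta\|\le1/4$ and $\|\tilde h\|_{C^1}\le1/4$. Since $\theta_i$ is closed on weak leaves, $\Gamma_w(h_p,\eta_p)=(h_{pw},\eta_{pw})$. The map $\Gamma_w$ is built from compositions and an inversion, so it is smooth; see~\cite{Ha} for calculus in Fr\'echet spaces. Differentiating the two equations we find
$$
D\Gamma_w(h,\eta)(\dot h,\dot\eta)=\big(A_1\cdot\dot h\circ\beta,\ \dot\eta\circ\beta+A_2\cdot\dot h\circ\beta-\mathrm{const}\big),
$$
where $A_1,A_2$ are smooth matrix functions and $\|A_1\|_\infty\le1/4$.

Write $|\cdot|_k$ for the supremum norm of the $k$-th derivative, and order the seminorms as $|h|_0,|h|_1,|\eta|_1,|h|_2,|\eta|_2,\dots$ From $|\eta|_1$ on, a seminorm of order $k$ of $\Gamma_w(h,\eta)$ is at most $4^{-k}$ times the same seminorm of $(h,\eta)$, plus a quantity bounded in terms of the preceding seminorms. So we can choose successive upper bounds for all the seminorms, starting with $\|h\|_{C^1}\le1/4$, which are preserved by all $\Gamma_w$ and satisfied by all $(h_p,\eta_p)$. These bounds define a compact convex set.

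On this set $D\Gamma_w$ is triangular with respect to the same seminorms, with diagonal entries at most $4^{-\max(k,1)}$ and uniformly bounded entries off the diagonal. Give the seminorms sufficiently rapidly decreasing positive weights, and let $\|v\|_k$ be the weighted sum of those of order at most $k$. This norm is equivalent to the $C^k$ norm for $k\ge1$, and
$$
\|D\Gamma_wv\|_k\le\tfrac12\|v\|_k\ \ (k\ge0),\qquad\|D\Gamma_wv\|_k\le2^{-k}\|v\|_k+\|v\|_{k-1}\ \ (k\ge1).
$$

Now do the same for futures, using $f_w^{-1}$, and for both flows. Taking the product of the four spaces, with the sums of the norms, we obtain a Fr\'echet space, a compact convex set $\cG$ in it, and continuous maps $\iota\colon\Omega_{ij}\to\cG$. For words $a,b$ of length $n_0$ fix decompositions into elementary words, and let $\Gamma_{a,b}$ be the corresponding product of graph transforms. For words of length $ln_0$ define $\Gamma_{a,b}$ as the composition of $l$ such maps. Then $\Gamma=\Gamma_{a,b}$ preserves $\cG$, satisfies $\iota(pa,bq)=\Gamma\iota(p,q)$, and on $\cG$
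\begin{gather}
\|D\Gamma v\|_k\le2^{-l}\|v\|_k,\qquad\|D\Gamma v\|_k\le2^{-kl}\|v\|_k+2\|v\|_{k-1},\label{eq_lin}\\
\|D^j\Gamma(v_1,\dots,v_j)\|_k\le C_{l,j,k}\|v_1\|_{k+j}\cdots\|v_j\|_{k+j}.\label{eq_loss}
\end{gather}
To see~\eqref{eq_loss}, view $\Gamma(\xi+\sum t_iv_i)$, $\xi\in\cG$, as a function of the parameters $t_i$ and the space variable together. It is given by the implicit function theorem. Hence its derivatives of order at most $k+j$ at $t=0$ are bounded when the $v_i$ are bounded in $C^{k+j}$. Multilinearity then gives the product bound.

Finally, take an unstable pair $(h,\eta)$ and a stable pair $(h',\eta')$ for the same flow. Their graphs meet at a single point $(u,s)$, and $\eta(u)-\eta'(s)$ is a smooth function of the two pairs. Let $\Psi_0$ be this function for the first flow minus this function for the second flow. As above, $|D^j\Psi_0(v_1,\dots,v_j)|\le C_j\prod\|v_i\|_j$ on $\cG$. Put $G=\Psi_0\circ\iota$. Adding up the four legs of the loop we get
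\begin{equation}\label{eq_box}
\Delta((p,q),(p',q'))=G(p,q)-G(p',q)-G(p,q')+G(p',q').
\end{equation}

\subsection{Proof of Lemma~\ref{lemma_LY}}
Fix $N$ with $N\log2>An_0$ and let $r_k=k(N+1)$. For a smooth function $\Psi$ defined near $\cG$ put
$$
[\Psi]_k=\sup\{|D^k\Psi(\xi)(v_1,\dots,v_k)|:\ \xi\in\cG,\ \|v_i\|_{r_k}\le1\},\qquad\|\Psi\|=\max_{0\le k\le N}[\Psi]_k .
$$
Let $1\le k\le N$ and $\|v_i\|_{r_k}\le1$. By the chain rule $D^k(\Psi\circ\Gamma)(v_1,\dots,v_k)$ is the sum of the main term
$$
D^k\Psi(D\Gamma v_1,\dots,D\Gamma v_k)
$$
and of terms $D^j\Psi(w_1,\dots,w_j)$ with $1\le j<k$. Since $r_j+1+N\le r_k$, estimate~\eqref{eq_loss} gives $\|w_i\|_{r_j+1}\le C_{l,N}$. In particular, for $l=1$ we have
$$
[\Psi\circ\Gamma]_0\le[\Psi]_0,\qquad[\Psi\circ\Gamma]_k\le\tfrac12[\Psi]_k+C_N\sum_{1\le j<k}[\Psi]_j .
$$
Iterating this triangular system we obtain, with a constant independent of $l$,
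\begin{equation}\label{eq_bounded}
\|\Psi\circ\Gamma\|\le C_N\|\Psi\|.
\end{equation}

We claim that every sequence with $\|\Psi_\nu\|\le1$ has a subsequence for which
\begin{equation}\label{eq_qc}
\limsup_{\nu,\nu'\to\infty}\|(\Psi_\nu-\Psi_{\nu'})\circ\Gamma\|\le8N2^{-Nl}.
\end{equation}
For $j<N$ and fixed $w_i$, the functions $\xi\mapsto D^j\Psi_\nu(\xi)(w_1,\dots,w_j)$ are uniformly bounded and equicontinuous on the compact convex set $\cG$, because $[\Psi_\nu]_{j+1}\le1$. Sets which are bounded for $\|\cdot\|_{r_j+1}$ are totally bounded for $\|\cdot\|_{r_j}$. By the Arzel\`a--Ascoli theorem and a diagonal argument we may therefore assume that, for all $0\le j<N$, these functions form a Cauchy sequence, uniformly in $\xi\in\cG$ and in $\|w_i\|_{r_j+1}\le1$.

Apply the chain rule to $\Psi=\Psi_\nu-\Psi_{\nu'}$, for which $\|\Psi\|\le2$. Then $[\Psi\circ\Gamma]_0$ and all the terms with $j<k$ tend to zero uniformly. For $k=N$ the main term is at most $2\cdot2^{-Nl}$ by~\eqref{eq_lin}. For $1\le k<N$ choose a finite subset of the unit ball of $\|\cdot\|_{r_k}$ which is $2^{-Nl}$-dense in this ball for $\|\cdot\|_{r_k-1}$. Let $v_i'$ be an element of this subset nearest to $v_i$. Since $r_k\ge N$, the second inequality in~\eqref{eq_lin} gives
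$$
\|D\Gamma(v_i-v_i')\|_{r_k}\le4\cdot2^{-Nl}.
$$
So replacing all $v_i$ by $v_i'$ changes the main term by at most $8N2^{-Nl}$. The vectors $D\Gamma(\xi)v_i'$ are bounded in every norm, hence the new main term tends to zero uniformly. This proves~\eqref{eq_qc}.

In each space $C(\Omega_{ij})$ let $\cK$ be the uniform closure of $\{\Psi\circ\iota:\|\Psi\|\le1\}$, and define
$$
\|g\|_*=\inf\{t>0:\ g\in t\cK\}.
$$
Take $n=ln_0$, with $l$ so large that $C_N\le e^n$ in~\eqref{eq_bounded} and $8N2^{-Nl}<e^{-An}$. Property (1) holds because $[\Psi]_0,[\Psi]_1\le1$ and $\iota$ is continuous. Property (2) follows from~\eqref{eq_box} and $\|\Psi_0\|<\infty$, and (3) follows from~\eqref{eq_bounded}.

Suppose that (4) fails for every $\eps$. Then there are words $a,b$ and a sequence $g_\nu\in\cK$, tending to zero uniformly, with $(g_\nu)_{a,b}\notin e^{-An}\cK$. As $\cK$ is closed, we can perturb $g_\nu$ and assume that $g_\nu=\Psi_\nu\circ\iota$ with $\|\Psi_\nu\|\le1$. By~\eqref{eq_qc}, along a subsequence $(g_\nu-g_{\nu'})_{a,b}\in e^{-An}\cK$ for all large $\nu$ and $\nu'$. Letting $\nu'\to\infty$ we get $(g_\nu)_{a,b}\in e^{-An}\cK$, a contradiction. \qed

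\section{Counting periodic orbits}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Lemma~\ref{lemma_zero} it remains to prove (ii) under our standing assumption on $\Delta$. We may assume that $T$ is large.

The stable part of the boundary of the Markov family is forward invariant and the unstable part is backward invariant. So the periodic orbits which meet the boundary lie in a proper closed invariant set. The pressure of $\psi$ on this set is less than $P(\psi)$, because the equilibrium state is unique and has full support. These orbits therefore contribute at most $Ce^{(P(\psi)-c)T}$, which is acceptable since $|I|\ge e^{-T}$. We discard them.

Let $F(x)$ be the value of $PCF$ on the orbit segment from $\pi x$ to $\pi\sigma x$. This function is H\"older: for some $\alpha>0$ it varies by at most $Ce^{-\alpha k}$ on each cylinder $[x_{-k}\dots x_k]$. Push the stable legs of the loop defining $\Delta$ forward along the orbits, and the unstable legs backward. As the forms $\theta_i$ are closed on weak leaves, we obtain
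\begin{equation}\label{eq_series}
\Delta((p,q),(p',q'))=\sum_{j\in\Z}\big[F\sigma^j(p,q)-F\sigma^j(p',q)-F\sigma^j(p,q')+F\sigma^j(p',q')\big].
\end{equation}

Let $\mu$ be the Gibbs measure of the potential $\int_0^{r(x)}(\psi(X^t\pi x)-P(\psi))\,dt$, which has zero pressure~\cite{PP}. Each remaining orbit $\gamma$ with $T<\ell(\gamma)\le T+1$ is coded by a periodic orbit of $\sigma$ of least period $n\ge c_2T$. It thus gives $n$ closed words $w$ of length $n$. For each of them $\mu[w]$ is comparable to $\exp(\int_\gamma\psi-P(\psi)T)$, and the sum of $F$ over the periodic orbit is $\Pi(\gamma)$. It is therefore enough to show that
\begin{equation}\label{eq_goal}
\sum_w\mu[w]\le C|I|^\delta,
\end{equation}
where the sum is over the words coming from orbits with $\Pi(\gamma)\in I$.

Let $m=1+\lfloor\frac{c_2}4\log(1/|I|)\rfloor$, so that $3m\le n$. Write $w=bva$, where $a$ and $b$ have length $m$. Then $\mu[w]\le C\mu[v]\mu[a]\mu[b]$. Fix $v$, and fix the symbol with which $b$ starts and $a$ ends. Let $\Pi(a,b)$ be the sum of $F$ over one period of the sequence obtained by repeating $bva$. We claim that, if $x$ and $x'$ have central words $ab$ and $a'b'$, then
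\begin{equation}\label{eq_approx}
\big|\Pi(a,b)-\Pi(a',b)-\Pi(a,b')+\Pi(a',b')-\Delta(x,x')\big|\le Ce^{-\alpha m/2}.
\end{equation}
Indeed, sum over the period $-n/2<j\le n/2$ and compare with~\eqref{eq_series}. For $|j|\le m/2$ the corresponding terms differ by at most $Ce^{-\alpha(m-|j|)}$. For $j>m/2$ the $j$-th term of~\eqref{eq_series} is at most $Ce^{-\alpha j}$. In the periodic sequence, a position $m/2<j\le n/2$ is at distance $\min(j,n-m-j)\ge m/2$ from the copies of $a$. So replacing $a$ by $a'$ changes the $j$-th term by at most $Ce^{-\alpha\min(j,n-m-j)}$. The case $j<-m/2$ is symmetric, and summing the geometric series gives~\eqref{eq_approx}.

Let $\mathcal E$ be the set of pairs $(a,b)$ with $\Pi(a,b)\in I$. Two applications of the Cauchy--Schwarz inequality give
$$
\Big(\sum_{(a,b)\in\mathcal E}\mu[a]\mu[b]\Big)^4\le\sum\mu[a]\mu[b]\mu[a']\mu[b'],
$$
where the last sum is over the quadruples with $\{a,a'\}\times\{b,b'\}\subset\mathcal E$. By~\eqref{eq_approx}, the Gibbs property and Proposition~\ref{prop_nc}, the right-hand side is at most
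$$
C(\mu\times\mu)\big\{(x,x'):\ x_0=x_0',\ |\Delta(x,x')|\le2|I|+Ce^{-\alpha m/2}\big\}\le C|I|^{\delta'}
$$
for some $\delta'>0$.

It remains to sum over $v$. Every orbit segment with itinerary $v$ has duration within $Cm$ of $T$. Since $r$ is bounded below, a sequence can start with at most $Cm$ of the words $v$, and so $\sum\mu[v]\le Cm$. Thus the sum in~\eqref{eq_goal} is at most $Cm|I|^{\delta'/4}\le C|I|^{\delta'/5}$.
\end{proof}

\section{Conjugacy and marked length spectrum rigidity}

We first extend the first part of~\cite[Theorem 5.2]{GRH} to all transitive Anosov flows and all sets of full pressure.

\begin{theorem}
Let $H$ be an orbit equivalence between transitive Anosov flows $X_1^t$ and $X_2^t$. Assume that $\ell(H\gamma)=\ell(\gamma)$ on a set of full pressure. Then there is a smooth closed 1-form $\omega$ with $\omega(X_1)>-1$ such that $X_2^t$ is conjugate to the flow generated by $X_1/(1+\omega(X_1))$.
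\end{theorem}

\begin{proof}
Theorem~\ref{thm_main} with $\phi_1=\phi_2=-1$ gives $\ell(H\gamma)=\ell(\gamma)+\int_\gamma\omega$ for all $\gamma$. We have $\ell(H\gamma)\ge c\ell(\gamma)$, and periodic measures are dense. Hence $\int\omega(X_1)d\nu>-1$ for every invariant probability measure $\nu$. By~\cite[Lemma 4.5]{GRH}, $\omega$ can then be changed within its cohomology class so that $\omega(X_1)>-1$. Now $H$ matches all periods of the reparametrized flow with those of $X_2^t$, and this implies conjugacy~\cite[Theorem 5.1]{GRH}.
\end{proof}

For a negatively curved metric $g$ and a nontrivial free homotopy class $\alpha$, let $\ell_g(\alpha)$ be the length of the closed geodesic in $\alpha$. Let $h(g)$ be the topological entropy of the geodesic flow.

\begin{theorem}\label{thm_mls}
Let $g,g_1,g_2$ be smooth negatively curved metrics on a closed manifold $S$. Let $E$ be a set of free homotopy classes such that
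$$
\limsup_{T\to\infty}\frac1T\log\#\{\alpha\in E:\ \ell_g(\alpha)\le T\}=h(g).
$$
If $\ell_{g_1}=\ell_{g_2}$ on $E$, then $\ell_{g_1}=\ell_{g_2}$ on all classes. If moreover $S$ is a surface, then $g_1$ and $g_2$ are isometric.
\end{theorem}

\begin{proof}
Non-primitive classes have growth rate $h(g)/2$, so we may remove them from $E$. Let $X_i^t$ be the geodesic flow of $g_i$. The three geodesic flows are related by H\"older orbit equivalences which respect free homotopy classes. In particular, there is a positive H\"older function $k$ whose periods for $X_1^t$ are the $g$-lengths. By Abramov's formula $\psi=-h(g)k$ has zero pressure.

For every $\eps>0$ there are arbitrarily large $T$ such that the classes in $E$ with $T<\ell_g\le T+1$ have total $\psi$-weight at least $e^{-\eps T}$. Their $g_1$-lengths lie in $[cT,CT]$. Hence $E$ has full pressure for $X_1^t$. Theorem~\ref{thm_main} with $\phi_1=\phi_2=1$ shows that $\ell_{g_1}-\ell_{g_2}$ is given by a class in $H^1(T^1S,\R)\simeq H^1(S,\R)$. Reversing a closed geodesic preserves both lengths and changes the sign of this pairing. Therefore $\ell_{g_1}=\ell_{g_2}$. For surfaces we conclude by the theorem of Croke~\cite{Cr} and Otal~\cite{Ot}.
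\end{proof}

\begin{remark}
Theorem~\ref{thm_mls} contains the polynomial density statement proposed in~\cite{C2}. The rate $h(g)$ is optimal: there are sets of growth rate arbitrarily close to $h(g)$ which do not determine the marked length spectrum~\cite[Section 1]{C1}.
\end{remark}

\section{Two examples}

The first example shows that the growth rate in Theorem~\ref{thm_livshits} cannot be lowered, for any flow. It is the analogue of the example from~\cite{C1} just mentioned.

\begin{proposition}
For every transitive Anosov flow and every $\eps>0$ there is a smooth function which is not an abelian coboundary and whose periods vanish on a set of orbits of growth rate greater than $h_{top}-\eps$.
\end{proposition}

\begin{proof}
Let $n$ be a large multiple of the period of $\Sigma$. Take all closed words of length $n$ at a fixed symbol, except one, and concatenate them freely. The resulting orbits fill a compact invariant set $\Lambda$ of entropy less than $h_{top}$, so $\Lambda\ne M$. For $\psi=0$ the total $\mu$-measure of the chosen words is bounded below independently of $n$. By the Gibbs property, the periodic orbits in $\Lambda$ have growth rate at least $h_{top}-C/n$.

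Choose $\dim H^1(M,\R)+1$ periodic orbits $\gamma_i$ outside $\Lambda$, and smooth functions $\phi_j$ vanishing on $\Lambda$ with $\int_{\gamma_i}\phi_j=\delta_{ij}$. By counting dimensions, one of the $\phi_j$ is not an abelian coboundary.
\end{proof}

The second example shows that for H\"older functions even polynomial density is not enough.

\begin{proposition}
Let $X^t$ be the suspension, with roof $1$, of the toral automorphism $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $0<\alpha<1$. There are $C>0$ and a function $\phi\in C^\alpha$, which is not an abelian coboundary, such that for all large even $T$ at least $T^{-C}e^{h_{top}T}$ periodic orbits of length $T$ have $\int_\gamma\phi=0$.
\end{proposition}

\begin{proof}
Take the Cantor staircase of the symmetric Cantor set of dimension $\alpha$. From four copies of it build an odd $\alpha$-H\"older function $f\colon\R/\Z\to[-1,1]$, which is locally constant off a Cantor set $K=-K$. The $\rho$-neighborhood of $K$ is covered by $C\rho^{-\alpha}$ intervals of length $\rho$. Outside this neighborhood $f$ takes values in $2^{-k}\Z$, where $2^k\le C\rho^{-\alpha}$. Let $F(x)=f(x_1)$ and $\phi(x,t)=F(x)b(t)$, where $b$ is a smooth bump function on $(0,1)$ with integral $1$. The periods of $\phi$ are the Birkhoff sums $S_nF$ over periodic orbits of $A$.

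The first cohomology of the suspension is spanned by $dt$, and $F(0)=0$. So if $\phi$ were an abelian coboundary, all its periods would vanish, and the sums $S_nF$ would be uniformly bounded by the Livshits theorem. But the functions $F\circ A^j$ are pairwise independent and have mean zero. Hence $\|S_nF\|_{L^2}^2=n\|f\|_{L^2}^2$ is unbounded.

Let $T=2L$. The finite group $G=\{x:A^Lx=-x\}$ is $A$-invariant and has at least $e^{h_{top}L}$ elements. The coordinate $x_1$ is uniformly distributed on a subgroup of $\R/\Z$. This subgroup has order at least $|G|^{1/2}$, because $x_1$ and $(Ax)_1$ determine $x$. Take $\rho=L^{-2/(1-\alpha)}$. Then the proportion of $x\in G$ with $\operatorname{dist}(x_1,K)\le\rho$ is at most $CL^{-2}$. So at least half of the points $x\in G$ satisfy $\operatorname{dist}((A^jx)_1,K)>\rho$ for $0\le j<L$. By the pigeonhole principle, among them there is a set $G'$ of diameter at most $\rho^2$, with $|G'|\ge L^{-C}|G|$, on which $S_LF$ is constant.

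For $x,x'\in G'$ the closed pseudo-orbit
$$
x,\ Ax,\ \dots,\ A^{L-1}x,\ -x',\ -Ax',\ \dots,\ -A^{L-1}x'
$$
is $\rho/2$-shadowed by a point $y$ with $A^Ty=y$. Then $S_TF(y)=S_LF(x)-S_LF(x')=0$. By expansivity, distinct pairs give distinct points $y$. Only $O(Le^{h_{top}L})$ of these points have least period smaller than $T$, and the count follows.
\end{proof}

Our proof of Theorem~\ref{thm_livshits} is written for $C^\infty$ functions, and the example excludes all H\"older exponents less than $1$. We leave the intermediate range open.

\begin{question}
Given a transitive Anosov flow, what is the least regularity of $\phi$ for which Theorem~\ref{thm_livshits} holds? Is there a finite $r$ such that $C^r$ is enough for all flows?
\end{question}

\end{document}
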